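\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\lx}{\langle x\rangle}
\newcommand{\ly}{\langle y\rangle}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\fm}{\mathfrak{m}}

\title[Foliations and the sharp range of Schoen's conjecture]{Area-minimizing foliations of asymptotically flat manifolds and the sharp range of Schoen's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

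\begin{document}

\begin{abstract}
We construct a foliation by area-minimizing hypersurfaces in every asymptotically flat end of dimension $n\ge4$ and of any order $\tau>0$. If the mass is positive and $\tau>n-3$, we show that free boundary minimizers in large coordinate cylinders drift to infinity at a definite rate, whatever the dimension and the sign of the scalar curvature. This proves the version of Schoen's conjecture due to He, Shi and Yu for all $n\geq 4$. An example shows that this version is false at $\tau=n-3$ when $n\ge5$. For limits of isoperimetric regions we prove the conjecture in all dimensions and on the whole range $\tau>\frac{n-2}{2}$, which answers a question of Eichmair and Koerber.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Schoen conjectured that an asymptotically flat (AF) manifold $(M^n,g)$ with nonnegative scalar curvature is Euclidean as soon as it contains a noncompact area-minimizing boundary. Here $\partial\Omega$ is called area-minimizing if no change of $\Omega$ inside a compact set decreases its perimeter. For $n=3$ this is a theorem of Chodosh and Eichmair \cite[Theorem 1.6]{CCE16}. In higher dimensions such boundaries are abundant, as Schoen and Yau observed \cite{SY79b} (see also \cite{EK23}), so a stronger minimizing property is needed. Carlotto \cite{Car16} found one for asymptotically Schwarzschild metrics.

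Two versions of the conjecture are known for general AF metrics of order $\tau$. Eichmair and Koerber \cite{EK23} proved it for limits of isoperimetric surfaces when $4\le n\le7$ and $\tau>n-3$. He, Shi and Yu \cite{HSY24} proved it for globally minimizing hypersurfaces when $4\le n\le 7$ and $\tau>\max\{\frac{n-1}2,n-3\}$, and later reached $n=8$ \cite{HSY25,HSY26}. Their argument rests on a foliation by area-minimizing hypersurfaces, which they construct for $\tau>\frac{n-1}{2}$: in \cite{HSY24} for $4\le n\le7$, and in \cite{HSY26} for all $n\ge4$ and arbitrary other ends (of bounded geometry, in the case of the leaves near the core).

We remove the upper bounds on the dimension and extend the range of $\tau$ in all three results. Let $E$ be an AF end of $M$ in the sense of Definition \ref{def:AF}, with coordinates $x=(y,z)\in\R^{n-1}\times\R$. Nothing is assumed about the other ends unless we say so. A boundary $\partial\Omega$ is \emph{asymptotic} to the graph of $u$ if, for each $\delta>0$ and all large $|x|$, the set $\Omega$ contains the points with $z<u(y)-\delta$ and omits those with $z>u(y)+\delta$. The order of an end can always be lowered, so the first theorem applies to every $\tau>0$.

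\begin{theorem}\label{thm:foliation}
Let $n\ge4$ and let $E$ be an AF end of order $\tau\in(0,n-2)$, $\tau\ne1$. There are $t_0,C>0$ and smooth functions $u_t:\R^{n-1}\to\R$, $t\in\R$, whose graphs $\Sigma_t$ have the following properties.

(1) The map $(y,t)\mapsto(y,u_t(y))$ is a $C^1$ diffeomorphism of $\R^n$, and
\[
|u_t-t|+\rho|Du_t|+\rho^2|D^2u_t|\le C\rho^{1-\tau},\qquad \rho=(1+t^2+|y|^2)^{1/2}.
\]

(2) For $|t|\ge t_0$, $\Sigma_t$ lies in $E$ and is an area-minimizing boundary in $M$. These leaves foliate the regions above $\Sigma_{t_0}$ and below $\Sigma_{-t_0}$. For $|t|>t_0$, every area-minimizing boundary asymptotic to $\Sigma_t$ has $\Sigma_t$ as a component, and equals $\Sigma_t$ if $M$ has one end.

(3) For every $t\in\R$ there is an area-minimizing boundary asymptotic to $\Sigma_t$ which, far out in $E$, is a smooth graph $u$ with $u-u_t=O(|y|^{-\sigma})$ for all $\sigma<n-3$. If $M$ has one end, then for all but countably many $t$ any two area-minimizing boundaries asymptotic to $\Sigma_t$ agree outside a compact set.
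\end{theorem}

When $\tau>1$ the leaves are asymptotic to the hyperplanes $\{z=t\}$. This includes the whole range $\tau>\frac{n-2}2$ in which the mass is defined. It can fail for $\tau=1$: in Euclidean space with the chart $(y,z+\log|x|)$, an area-minimizing boundary asymptotic to a coordinate hyperplane would have a flat blow-down and so be a Euclidean hyperplane, which is impossible. By \cite{CCE16}, the theorem is false for $n=3$.

Next we turn to the free boundary problem of \cite{HSY24}. Put
\[
M_r=M\setminus\{x\in E:|x|\ge r\},\qquad C_R=M\setminus\{x\in E:|y|\ge R\}.
\]
Let $\mathcal F_R$ consist of the boundaries $\partial\Omega\cap C_R$, where $\Omega\subset C_R$ has finite perimeter in $C_R$ and, for some $a>0$, contains the points of $C_R\cap E$ with $z<-a$ and omits those with $z>a$.

\begin{theorem}\label{thm:drift}
Let $n\ge4$, let $E$ have mass $m>0$, and put $\eta(R)=R^{n-2}\sup_{|y|=R}|\partial g|$. There are $c,r_0>0$ such that no minimizer of area in $\mathcal F_R$ meets $M_r$ whenever
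\[
r_0\le r\le R/4\qquad\text{and}\qquad r\,\eta(R)\le c .
\]
In particular, if $|\partial g|=o(|x|^{2-n})$, then the minimizers, when they exist, leave every compact set as $R\to\infty$. If $E$ has order $\tau\in(n-3,n-2]$, then for large $R$ they avoid $M_r$ with $r=c'R^{\tau-n+3}$, where $c'>0$ is a constant.
\end{theorem}

In contrast with \cite{HSY24,HSY25,HSY26}, the scalar curvature is allowed to change sign.

\begin{definition}[\cite{HSY24}]
A hypersurface $\Sigma$ is globally minimizing if, for some sequence $R_i\to\infty$, it is transversal to $\partial C_{R_i}$ and $\Sigma\cap C_{R_i}$ has least area in $\mathcal F_{R_i}$.
\end{definition}

One would like such a hypersurface to force flatness whenever the mass is defined. This is true for $n=4$, where $\frac{n-2}{2}=n-3$. For $n\geq5$ it is false, and we find the exact threshold.

\begin{theorem}\label{thm:schoen}
(1) Let $n\ge4$. Suppose that $R_g\ge0$, that $M$ has finitely many ends, each AF with a mass, and that $|\partial g|=o(|x|^{2-n})$ in $E$ (for example, $\tau>n-3$). If $M$ contains a globally minimizing hypersurface, then $M$ is isometric to $\R^n$.

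(2) For every $n\ge5$ there is a metric on $\R^n$, AF of order $n-3$, with positive integrable scalar curvature and positive mass, for which $\{z=0\}\cap C_R$ is the unique minimizer in $\mathcal F_R$ for every $R>1$.
\end{theorem}

The example exploits the dependence of the cylinders on the chart. The isoperimetric version of the conjecture involves no chart. Eichmair and Koerber asked whether it holds for all $\tau>\frac{n-2}2$, and noted that this would take a different strategy (see the remark after the main results in \cite{EK23}). We show that it does. Let $I(V)$ be the infimum of the perimeters of sets of volume $V$, let $\omega$ be the area of the unit $(n-1)$-sphere, and write $V=\omega s^n/n$.

\begin{theorem}\label{thm:iso}
Let $n\ge3$ and let $M$ have one end, which is AF of order $\tau>\frac{n-2}2$ and has mass $m$.

(1) As $V\to\infty$,
\[
I(V)=\omega s^{n-1}-\tfrac12(n-1)\,\omega\max\{m,0\}\,s+o(s).
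\]

(2) If $m>0$ and $\delta>0$, then every isoperimetric region $\Omega$ of sufficiently large volume $V$ satisfies $M_{(1-\delta)s}\subset\Omega\subset M_{(1+\delta)s}$.

(3) If $R_g\ge0$ and a sequence of isoperimetric regions converges in $L^1_{loc}$ to a set whose boundary is noncompact and area-minimizing, then $M$ is isometric to $\R^n$.
\end{theorem}

Parts (1) and (2) were known for asymptotically Schwarzschild metrics of positive mass \cite{EM13}, and for $n=3$ with $R_g\ge0$ \cite{CESY21,JL19}. Those cases also come with uniqueness of the large isoperimetric regions \cite{EM13,CESY21}, which we do not address.

Our proofs compare perimeters directly. They use neither the stability inequality nor dimension reduction, so singularities cause no difficulty. For Theorem \ref{thm:foliation} we flatten the core of $M$ and foliate the resulting $\R^n$ by minimal graphs. We then show that deforming a distant leaf into the core costs more area than the core can save. This is a form of strict minimality \cite{HS85}, which we prove with a sub-calibration as in \cite{DP09}.

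For Theorem \ref{thm:drift}, consider the area of the slice $\{z=t\}\cap C_R$. To first order in $g-\delta$, its second derivative in $t$ is $-\frac12\int R_g$ plus a wall term of size $\eta(R)$. This is the flux computation behind the use of cylinders in \cite{Sch89}. Positive mass therefore makes the area concave across the core, and a minimizer near the core should be improved by a vertical translation. The main work is to bound the nonlinear errors.

For Theorem \ref{thm:iso} we use spheres in place of slices. The first order term is the reduced area computed in \cite{EK24} for spheres that stay away from the core. We extend this expansion to arbitrary sets by means of the inequality of Fusco and Julin \cite{FJ14}. Julin \cite{Jul14} used that inequality in a similar way for the liquid drop model.

Section 2 fixes notation and collects elementary facts. Theorem \ref{thm:foliation} is proved in Section 3 and the other theorems in Section 4, which does not depend on Section 3. The Appendix contains the weighted estimate used in Section 3.

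\section{Preliminary}

Throughout, $(M^n,g)$ is smooth, complete, connected and without boundary.

\begin{definition}\label{def:AF}
An end $E$ is AF of order $\tau>0$ if it has a chart onto the complement of a ball in $\R^n$ in which
\[
|g_{ij}-\delta_{ij}|+|x||\partial g_{ij}|+|x|^2|\partial^2g_{ij}|=O(|x|^{-\tau}).
\]
We say that $E$ has mass $m$ if in addition $\tau>\frac{n-2}2$, $R_g\in L^1(E)$ and
\[
m=\frac1{2(n-1)\omega}\lim_{r\to\infty}\int_{|x|=r}(\partial_jg_{ij}-\partial_ig_{jj})\frac{x_i}{r}.
\]
\end{definition}

The mass does not depend on the chart \cite{Bar86}. The positive mass theorem is used only for Theorems \ref{thm:schoen}(1) and \ref{thm:iso}(3), in the following form.

\begin{theorem}\label{thm:pmt}
Suppose that $n\geq3$, $R_g\ge0$, and $M$ has finitely many ends, each AF with a mass. If one of the masses is nonpositive, then $M$ is isometric to $\R^n$.
\end{theorem}

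For $n\le7$ see \cite{SY79,Sch89}. In general it follows from \cite{BW26} by the classical density and rigidity arguments; see also \cite{KWW26}.

We write $d=n-1$, $e=\partial_z$ and $\lx=(1+|x|^2)^{1/2}$. Open Euclidean balls are denoted by $B_r(p)$ in $\R^n$ and by $D_r(y)$ in $\R^d$, and the center is omitted when it is $0$.

Given $\epsilon>0$, replace $g$ by $\lambda^{-2}g$ and $x$ by $x/\lambda$ with $\lambda$ large, and cut off $g-\delta$ between the radii $\frac12$ and $\frac34$. This produces a metric $\delta+h$ on all of $\R^n$ which agrees with $g$ for $|x|\ge\frac34$ and satisfies
\begin{equation}\label{eq:small}
|h|+\lx|\partial h|+\lx^2|\partial^2h|\le\epsilon\lx^{-\tau}.
\end{equation}
We call this metric $g$ as well. Our theorems are unaffected by the rescaling, so we assume \eqref{eq:small} with $\epsilon=\epsilon(n,\tau)$ small. Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $n$ and $\tau$.

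We refer to \cite{Mag12,Sim83} for sets of finite perimeter, and identify sets that differ by a null set. The perimeter and volume with respect to $g$ are $P$ and $V$, and the Euclidean ones are $\bar P$ and $|\cdot|$. If two sets of infinite perimeter differ only in a compact set, their perimeters are compared in a bounded neighborhood of it. We will often use
\begin{equation}\label{eq:submod}
P(F\cap F')+P(F\cup F')\le P(F)+P(F').
\end{equation}

Integrals, normals and divergences in $\R^n$ are Euclidean unless marked with $g$. If $\nu$ is the outer unit normal of $F\subset\R^n$, then $P(F)=\int_{\partial^*F}\Phi(x,\nu)$ with $\Phi=(g^{ij}\nu_i\nu_j\det g)^{1/2}$. For a unit vector $N$ put $k_N=\frac12(\tr h-h(N,N))$. The part of $\Phi$ that is linear in $h$ is $k_\nu$, so
\begin{equation}\label{eq:expand}
\Phi(x,\nu)=1+k_N\,N\cdot\nu+\Psi_N(x,\nu),\qquad
|\Psi_N|+\lx|\partial_x\Psi_N|\le C\epsilon\lx^{-\tau}\big(|\nu-N|+\lx^{-\tau}\big),
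\end{equation}
where $N$ and $\nu$ are held fixed in $\partial_x$.

If $E$ has mass $m$, put $\fm=\frac12(n-1)\omega m$ and $\cS=\partial_i\partial_jh_{ij}-\Delta\tr h$. Since $\cS=R_g+O(\lx^{-2-2\tau})$ and $2+2\tau>n$, the divergence theorem gives
\begin{equation}\label{eq:mass}
\cS\in L^1(\R^n),\qquad\int_{\R^n}\cS=4\fm .
\end{equation}

For $\Omega\subset M$ let $\hat\Omega=\{x\in\Omega\cap E:|x|>1\}$, viewed as a subset of $\R^n$. For $F\subset\R^n$, the \emph{graft} of $F$ onto $\Omega$ is the subset of $M$ that agrees with $F$ where $|x|>1$ and with $\Omega$ in $M_1$. Each of these operations creates at most the area of the unit sphere. So there is $C_0=C_0(n)$ such that
\begin{equation}\label{eq:graft}
P(\Omega)\le P(\text{graft of $F$ onto $\Omega$})\quad\Longrightarrow\quad P(\hat\Omega)\le P(F)+C_0 .
\end{equation}
The same holds for perimeters taken inside a cylinder.

Finally we recall the standard density estimate.

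\begin{lemma}\label{lem:density}
Let $B_s(p)\subset\{|x|>1\}$ and suppose that $P(\Omega)\le P(\Omega\cup B_\lambda(p))$ for all $\lambda<s$. If $|B_s(p)\setminus\Omega|\le cs^n$, then $B_{s/2}(p)\subset\Omega$.
\end{lemma}

\begin{proof}
Let $v(\lambda)=|B_\lambda(p)\setminus\Omega|$. The hypothesis gives $\bar P(\Omega;B_\lambda(p))\le Cv'$ for almost every $\lambda$. By the isoperimetric inequality, $v^{1-1/n}\le Cv'$. If $v(s/2)>0$, integration gives $v(s)\ge s^n/C$.
\end{proof}

\section{Construction of the area-minimizing foliation}

In this section $n$ and $\tau$ are as in Theorem \ref{thm:foliation}. We use the norms $\|\cdot\|_{j,\beta}$ and the spaces $X_\beta$ of the Appendix, with the weight $\rho=(1+t^2+|y|^2)^{1/2}$.

\subsection{Constructing the leaves}

\begin{proposition}\label{prop:leaves}
There are smooth functions $u_t$, $t\in\R$, whose graphs are minimal in $(\R^n,g)$ and which satisfy Theorem \ref{thm:foliation}(1) with the constant $C\epsilon$. Moreover $|\partial_tu_t-1|\le C\epsilon$, and $Du_t(y)$ is locally Lipschitz in $(y,t)$.
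\end{proposition}

\begin{proof}
The minimal graph equation has the form
\[
\mathcal M(u):=a^{ij}(x,Du)D_{ij}u+b(x,Du)=0,\qquad x=(y,u(y)),
\]
where $(a^{ij})$ is the inverse of the induced metric and $b$ is linear in the Christoffel symbols \cite[Chapter 7]{CM11}. For $|\xi|\le1$ the coefficients $a(x,\xi)$ and $b(x,\xi)$ satisfy
\begin{gather*}
|a-\delta|+|\partial_\xi a|\le C(|h|+|\xi|),\qquad |\partial_xa|+|b|+|\partial_\xi b|\le C|\partial h|,\\
|\partial_xb|\le C(|\partial^2h|+|\partial h|^2).
\end{gather*}

Put $\beta=1-\tau$, so that $\beta\in(2-d,1)$ and $\beta\neq0$. Fix $t$, and let $u=t'+v$ with $|t'-t|\le1$ and $\|v\|_{2,\beta}\le\kappa$, where $\kappa\ge\epsilon$ is small. Then $|Du|\le C\kappa\rho^{-\tau}$, and $\lx$ is comparable to $\rho$ on the graph of $u$. Let $L_u$ be the linearization of $\mathcal M$ at $u$. The second order coefficients of $L_u-\Delta$ are bounded by $C\kappa\rho^{-\tau}$. Its first and zeroth order coefficients are bounded by $C\kappa$ in $\|\cdot\|_{0,-1-\tau}$ and $\|\cdot\|_{0,-2-\tau}$ respectively. Hence, for each fixed $\beta'$,
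\begin{equation}\label{eq:linear}
\|(L_u-\Delta)w\|_{0,\beta'-2-\tau}\le C\kappa\|w\|_{2,\beta'} .
\end{equation}
Also $\|\mathcal M(t)\|_{0,\beta-2}\le C\epsilon$. By Lemma \ref{lem:weighted}, the map $v\mapsto v-\Delta^{-1}\mathcal M(t+v)$ is a contraction of a ball of radius $C\epsilon$ in $X_\beta$. Let $v_t$ be its fixed point and put $u_t=t+v_t$. The embedding $W^{2,p}\subset C^{1,1-d/p}$ and the Schauder estimates, applied on balls of radius $\rho/4$, give the stated pointwise bounds. Elliptic regularity shows that $u_t$ is smooth.

Now let $|s-t|\le1$, and let $L$ be the average of $L_u$ over the segment from $u_t$ to $u_s$. Then $L(u_s-u_t)=0$. Put $\gamma=\tau$ if $\tau<1$ and $\gamma=\tau-1$ if $\tau>1$. By \eqref{eq:linear} and Lemma \ref{lem:weighted}, $L$ is invertible on $X_\beta$ and on $X_{-\gamma}$, and $\|L1\|_{0,-\gamma-2}\le C\epsilon$. So there is a unique $\phi\in1+X_{-\gamma}$ with $L\phi=0$, and $\|\phi-1\|_{2,-\gamma}\le C\epsilon$. Put $\phi_{s,t}=\phi/\phi(0)$ if $\tau<1$ and $\phi_{s,t}=\phi$ if $\tau>1$. In both cases $u_s-u_t-(s-t)\phi_{s,t}$ belongs to $X_\beta$ and is annihilated by $L$. Thus
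\[
u_s-u_t=(s-t)\phi_{s,t},\qquad|\phi_{s,t}-1|+|D\phi_{s,t}|\le C\epsilon .
\]
It follows that $u_t$ and $Du_t$ are Lipschitz in $t$. By interior estimates, $u_t$ is continuous in $t$ with values in $C^2_{loc}$. Compactness and the uniqueness of $\phi$ then show that $\phi_{s,t}$ is continuous in $(s,t)$, locally uniformly in $y$. Therefore $\partial_tu_t=\phi_{t,t}$ exists and is continuous, and the proposition follows.
\end{proof}

\begin{remark}
If $\partial^jh=O(\lx^{-\tau-j})$ for all $j$, then $(t,v)\mapsto\mathcal M(t+v)$ is a smooth map. The implicit function theorem then shows that the foliation is smooth, and the estimate in Theorem \ref{thm:foliation}(1) extends to all derivatives.
\end{remark}

\subsection{Minimality and uniqueness of the distant leaves}

Let $\Theta(y,t)=(y,u_t(y))$. Both $D\Theta$ and $D\Theta^{-1}$ are bounded. Let $T$ be the function equal to $t$ on $\Sigma_t$, and put $F_t=\{T<t\}$ and $H_t=\{z<t\}$.

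\begin{lemma}\label{lem:strict}
If $F\subset\R^n$ has locally finite perimeter and $F\triangle F_t$ is bounded, then
\[
P(F)-P(F_t)\ge c\int_{F\triangle F_t}\frac{|T-t|}{|y|^2+|T-t|^2}\,dx .
\]
\end{lemma}

\begin{proof}
The $g$-unit normal $N_g$ of the foliation is locally Lipschitz, and $\divv_gN_g=0$ because the leaves are minimal. So
\[
P(F)-P(F_t)=\frac12\int_{\partial^*F}|\nu_g-N_g|_g^2\,d\mu_g .
\]
Let $F'=\Theta^{-1}(F)$, with normal $\nu'$. Pulling back by $\Theta$ distorts areas, and angles between covectors, by bounded factors, and it takes $dT$ to $dz$. Hence the right side is at least
\[
c\int_{\partial^*F'}(1-\nu'_z)=c\,\big(\bar P(F')-\bar P(H_t)\big).
\]
It remains to treat the Euclidean case, in which we may take $t=0$. Consider
\[
X=\Big(1-\frac{z^2}{16|x|^2}\Big)e+\frac{z}{4|x|^2}(y,0).
\]
Then $|X|\le1$, $X=e$ on $\{z=0\}$, and
\[
\divv X=\frac{z}{4|x|^2}\Big(d-\frac{5|y|^2}{2|x|^2}\Big).
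\]
Since $d\ge3$, the last factor is at least $\frac12$. The field $X$ is bounded and smooth away from the origin, so the divergence theorem gives
\[
\bar P(F')-\bar P(H_0)\ge\int(\chi_{F'}-\chi_{H_0})\divv X\ge\frac18\int_{F'\triangle H_0}\frac{|z|}{|x|^2}.\qedhere
\]
\end{proof}

For large $s$ we have $|T|\le\frac34s$ on $B_{s/2}$. In particular $\Sigma_{\pm s}$ lies in the common part of $M$ and $\R^n$. It bounds the subset $\Omega_{\pm s}$ of $M$ given by $\Omega_s=F_s\cup M_1$ and $\Omega_{-s}=F_{-s}$.

\begin{lemma}\label{lem:core}
There is $t_0$ such that the following holds for $s\ge t_0$. Suppose that $F_s\setminus\hat\Omega$ is bounded and that the perimeter of $\Omega\subset M$ cannot be decreased by adding a subset of $F_s\cap\{|x|>1\}$. Then $\Omega\supset F_s\setminus B_{s/5}$.
\end{lemma}

\begin{proof}
By \eqref{eq:graft}, $P(\hat\Omega)\le P(\hat\Omega\cup F_s)+C_0$. So \eqref{eq:submod} gives $P(\hat\Omega\cap F_s)\le P(F_s)+C_0$. On $B_{s/2}$ the integrand in Lemma \ref{lem:strict} is at least $c/s$, and hence $|B_{s/2}\setminus\hat\Omega|\le Cs$. For large $s$, Lemma \ref{lem:density} applies to the balls of radius $s/8$ centered on $\{|x|=s/4\}$. It shows that $\Omega$ contains the annulus $\frac3{16}s<|x|<\frac5{16}s$.

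Put $F=\hat\Omega\cup B_{s/4}$. The set $F_s\setminus F$ lies outside $B_{5s/16}$, where $F$ and $\Omega$ agree. Hence $P(F)\le P(F\cup F_s)$, now without an error term. Therefore $P(F\cap F_s)\le P(F_s)$, and Lemma \ref{lem:strict} gives $F_s\subset F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:foliation}(1), (2)]
Part (1) is contained in Proposition \ref{prop:leaves}. For (2) we may assume $t\ge t_0$, since the other case follows by reflecting $z$ and taking complements.

Let $U\Subset M$ be open, and let $\Omega$ have least perimeter among the sets that agree with $\Omega_t$ outside $U$. Lemma \ref{lem:core} applies with $s=t$, so $\Omega$ contains a neighborhood of $\{|x|=t/4\}$. With $F=\hat\Omega\cup B_{t/4}$ we get
\[
0\ge P(\Omega)-P(\Omega_t)=P(\Omega;M_{t/4})+P(F)-P(F_t).
\]
By Lemma \ref{lem:strict}, $F=F_t$ and $P(\Omega;M_{t/4})=0$. As $M_{t/4}$ is connected, $\Omega=\Omega_t$. Thus $\Omega_t$ is the \emph{only} minimizer among its compact perturbations.

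Now let $t>t_0$ and let $\partial\Omega$ be area-minimizing and asymptotic to $\Sigma_t$. Take $t_0\le s<t<s'$ and put $F=\hat\Omega\cup B_{t/4}$. Lemma \ref{lem:core} shows that $\Omega\supset F_s\setminus B_{s/5}$, so $F_s\subset F$. The set $F\setminus F_{s'}$ is bounded and lies outside $B_{t/2}$, so $P(F)\le P(F\cap F_{s'})$. By \eqref{eq:submod} and Lemma \ref{lem:strict}, $F\subset F_{s'}$. Letting $s,s'\to t$ shows that $\Omega=\Omega_t$ in $\{|x|>t/4\}$. If $M$ has one end, then $\Omega$ is a compact perturbation of $\Omega_t$, and so $\Omega=\Omega_t$.
\end{proof}

\subsection{The remaining leaves}

\begin{proof}[Proof of Theorem \ref{thm:foliation}(3)]
Fix $t_1>t_0$ and let $|t|<t_1$. In this proof constants may depend on $t_1$. First consider any area-minimizing boundary with
\begin{equation}\label{eq:sandwich}
\Omega_{-t_1}\subset\Omega\subset\Omega_{t_1}.
\end{equation}
Rescale the ball $B_{|y|/2}((y,0))$ to unit size. As $|y|\to\infty$, the metric tends to the Euclidean one in $C^2$. Since $u_{\pm t_1}=o(|y|)$, the set $\Omega$ tends to a half-space. By the De Giorgi--Allard regularity theorem \cite{Sim83} and the Schauder estimates, there is $r_1$, independent of $\Omega$, such that $\partial\Omega$ is a smooth graph $u$ over $\{|y|>r_1\}$. Moreover $|Du|+|y||D^2u|=o(1)$.

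\emph{Existence.} Exhaust $M$ by precompact open sets $U_j$. Let $\Omega^j$ have least perimeter among the sets that agree with $(F_t\setminus B_1)\cup M_1$ outside $U_j$. By \eqref{eq:submod} and the uniqueness of $\Omega_{\pm t_1}$ among their compact perturbations, $\Omega^j$ satisfies \eqref{eq:sandwich}. By \eqref{eq:graft}, $P(\hat\Omega^j)\le P(F_t)+C_0$. A subsequence converges to a set $\Omega$ with area-minimizing boundary which satisfies \eqref{eq:sandwich}. The function $w=u-u_t$ is bounded, and Lemma \ref{lem:strict} and Fatou's lemma give
\[
\int_{|y|>r_1}w^2|y|^{-2}\,dy<\infty .
\]
Also $w$ solves a linear equation $Lw=0$. The coefficients of $L-\Delta$ of orders two, one and zero are $o(1)$, $o(|y|^{-1})$ and $o(|y|^{-2})$. Interior estimates \cite[Chapter 9]{GT} therefore give $\zeta w\in X_{(2-d)/2}$, where $\zeta$ is a cutoff function that vanishes on a large ball and equals $1$ near infinity.

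Let $0<\sigma<d-2$. Let $\tilde L$ equal $L$ outside a ball and $\Delta$ inside it. If the ball is large, then $\tilde L$ is invertible on both $X_{(2-d)/2}$ and $X_{-\sigma}$ by Lemma \ref{lem:weighted}. Since $\tilde L(\zeta w)$ has compact support, $\zeta w\in X_{-\sigma}$.

\emph{Uniqueness.} Suppose that $M$ has one end. By \eqref{eq:submod} again, every area-minimizing boundary asymptotic to $\Sigma_t$ satisfies \eqref{eq:sandwich}. Let $\partial\Omega$ and $\partial\Omega'$ be area-minimizing and asymptotic to $\Sigma_s$ and $\Sigma_t$, where $-t_1<s<t<t_1$. Let $u$ and $u'$ be their graph functions. The set $\Omega\setminus\Omega'$ is bounded, so \eqref{eq:submod} shows that $\partial(\Omega\cap\Omega')$ is area-minimizing. Thus $\min\{u,u'\}$ is a smooth solution on $\{|y|>r_1\}$ which equals $u$ near infinity. The strong maximum principle gives $u\le u'$ on $\{|y|>r_1\}$.

If two boundaries asymptotic to $\Sigma_t$ differ over $\{|y|>r_1\}$, they enclose a nonempty open set there. By the ordering just proved, the open sets belonging to different values of $t$ are disjoint. So there are only countably many such $t$ in $(-t_1,t_1)$, and $t_1$ was arbitrary.
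\end{proof}

\section{On Schoen's conjecture}

In Sections 4.1 and 4.3 the end $E$ has a mass. After lowering its order we may assume that
\[
\tfrac{n-2}2<\tau<\tfrac{n-1}2,\qquad\text{so that}\qquad\alpha:=n-1-2\tau\in(0,1).
\]

\subsection{Free boundary minimizers in cylinders}

Let $n\ge4$. Then $1<\tau<d-1$, and we can fix $\theta$ with
\[
\alpha<\theta<\min\{1,\ d-1-\tau\}.
\]
Write $\bC_r=D_r\times\R$, $H_t=\{z<t\}\cap\bC_R$, $k=k_e$ and $\Psi=\Psi_e$. Call $F\subset\bC_R$ \emph{admissible} if it has finite perimeter in $\bC_R$ and $F\triangle H_0$ is bounded. For such $F$, for $r\le R$, and for $f\in C^1$, the divergence theorem applied to $fe$ gives
\begin{equation}\label{eq:vertical}
\int_{\partial^*F\cap\bC_r}f\nu_z=\int_{D_r}f(y,t)\,dy+\int_{\bC_r}(\chi_F-\chi_{H_t})\,\partial_zf .
\end{equation}
Define
\begin{gather*}
\cE_F(r)=\int_{\partial^*F\cap\bC_r}(1-\nu_z)=\bar P(F;\bC_r)-|D_r|,\\
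J_F(r)=\int_{\partial^*F\cap\bC_r}\ly^{-\tau}\big(|\nu-e|+\ly^{-\tau}\big),\qquad a(t)=\int_{D_R}k(y,t)\,dy .
\end{gather*}
We have $|\nu-e|^2=2(1-\nu_z)$ and $\ly^{-2\tau}\le\ly^{-2\tau}\nu_z+(1-\nu_z)$. Together with \eqref{eq:vertical}, these give
\begin{equation}\label{eq:J}
J_F(r)\le C\big(\cE_F(r)+r^\alpha\big),\qquad1\le r\le R .
\end{equation}
By \eqref{eq:expand} and \eqref{eq:vertical}, for every $t$,
\begin{equation}\label{eq:perimeter}
P(F;\bC_R)=|D_R|+\cE_F(R)+a(t)+\int_{\bC_R}(\chi_F-\chi_{H_t})\,\partial_zk+\int_{\partial^*F\cap\bC_R}\Psi .
\end{equation}

Now let $R$ be large, let $\partial\Omega$ minimize area in $\mathcal F_R$, and put $F=\hat\Omega$, $\cE=\cE_F$ and $J=J_F$. By \eqref{eq:graft},
\begin{equation}\label{eq:almost}
P(F;\bC_R)\le P(F';\bC_R)+C_0\qquad\text{for all admissible }F'.
\end{equation}
We begin by assigning a height to $F$.

\begin{lemma}\label{lem:hardy}
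There is $t\in\R$ such that, for $0\le\sigma<d-1$,
\[
\int_{F\triangle H_t}\ly^{-1-\sigma}\le C_\sigma\int_{\partial^*F\cap\bC_R}\ly^{-\sigma}|\nu-e| .
\]
\end{lemma}

\begin{proof}
Taking $F'=H_0$ in \eqref{eq:almost} gives $\cE(R)\le C\epsilon R^d+C\le\frac14|D_R|$. Let $v(z)$ be the measure of the slice of $F$ at height $z$. For $z<z'$ outside a null set,
\[
v(z')-v(z)=-\int_{\partial^*F\cap\bC_R\cap(\R^d\times(z,z'))}\nu_z\le\cE(R)\le\tfrac14|D_R| .
\]
Let $t$ be the essential supremum of $\{z:v(z)\ge\frac12|D_R|\}$. Then almost every slice $A$ of $F\triangle H_t$ has $|A|\le\frac34|D_R|$. The relative isoperimetric inequality gives $|A|\le CR\,\bar P(A;D_R)$.

The field $Y=(1-|y|^2/R^2)\ly^{-1-\sigma}y$ vanishes on $\partial D_R$. In $D_R$ it satisfies $|Y|\le\ly^{-\sigma}$ and
\[
\divv Y\ge\Big(d-1-\sigma-C\frac{|y|^2}{R^2}\Big)\ly^{-1-\sigma}\ge\frac{d-1-\sigma}2\ly^{-1-\sigma}-C_\sigma R^{-1-\sigma}.
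\]
Integrating over $A$ and using the bound on $|A|$, we obtain
\[
\int_A\ly^{-1-\sigma}\le C_\sigma\int_{\partial^*A\cap D_R}\ly^{-\sigma}.
\]
Now integrate in $z$ and use the coarea formula. The coarea factor is the length of the horizontal part of $\nu$, which is at most $|\nu-e|$.
\end{proof}

We fix this $t$ for the rest of the subsection. The next lemma bounds the excess at all scales. Its second step is modeled on the monotonicity formula for energy minimizing maps \cite{SU82}.

\begin{lemma}\label{lem:excess}
We have $\cE(r)+J(r)\le Cr^\alpha$ for $1\le r\le R$.
\end{lemma}

\begin{proof}
\emph{Step 1: the scale $R$.} By \eqref{eq:small}, \eqref{eq:expand} and Lemma \ref{lem:hardy} with $\sigma=\tau$, the two integrals in \eqref{eq:perimeter} are bounded by $C\epsilon J(R)$. Also $P(H_t;\bC_R)\le|D_R|+a(t)+CR^\alpha$. So \eqref{eq:almost} and \eqref{eq:J} give $\cE(R)\le C\epsilon\,\cE(R)+CR^\alpha$, and hence $\cE(R)\le CR^\alpha$.

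\emph{Step 2: smaller scales.} The horizontal field
\[
Y(y,z)=(y,0)\int_0^1\lambda^{d-1}\partial_zk(\lambda y,z)\,d\lambda
\]
satisfies $\divv Y=\partial_zk$. Since $\tau<d-1$, it also satisfies $|Y|\le C\epsilon\ly^{-\tau}$. The field $W=ke-Y$ is divergence free, and $k\nu_z=W\cdot\nu+Y\cdot(\nu-e)$. By \eqref{eq:expand} and \eqref{eq:J}, every admissible $F'$ satisfies
\begin{equation}\label{eq:local}
\Big|P(F';\bC_r)-|D_r|-\cE_{F'}(r)-\int_{\partial^*F'\cap\bC_r}W\cdot\nu\Big|\le C\epsilon\big(\cE_{F'}(r)+r^\alpha\big).
\end{equation}

Take $r\in(1,R)$ with $P(F;\partial\bC_r)=0$. Let $F'$ be the image of $F$ under the map that equals $(y,z)\mapsto(|y|y/r,z)$ in $\bC_r$ and is the identity elsewhere. This map is locally bi-Lipschitz away from the axis, which is closed and $\mathcal H^{n-1}$-null. With $\lambda=|y|/r$, its horizontal singular values are $2\lambda,\lambda,\dots,\lambda$. Write $\nu=(\nu_y,\nu_z)$. The area formula gives
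\[
\cE_{F'}(r)\le\int_{\partial^*F\cap\bC_r}2\lambda^d\Big(\sqrt{\lambda^{-2}|\nu_y|^2+\nu_z^2}-\nu_z\Big).
\]
The bracket is at most $\lambda^{-2}(1-\nu_z)$. For $\nu_z\ge0$ this is seen by rationalizing, and for $\nu_z<0$ the bracket is at most $\lambda^{-1}+|\nu_z|$. In particular $F'$ is admissible. Put $Z(r)=\int_0^r\cE$. Since $d\ge3$,
\[
\cE_{F'}(r)\le2\int_{\partial^*F\cap\bC_r}\frac{|y|}r(1-\nu_z)=2\cE(r)-\frac2rZ(r).
\]

The sets $F$ and $F'$ have the same trace on $\partial\bC_r$, so $W$ has the same flux through their boundaries. Thus \eqref{eq:almost} and \eqref{eq:local} yield $\cE(r)\le\cE_{F'}(r)+C\epsilon\,\cE(r)+Cr^\alpha$. In other words,
\[
2Z(r)\le(1+C\epsilon)\,rZ'(r)+Cr^{1+\alpha}\qquad\text{for almost every }r\in(1,R).
\]
For small $\epsilon$, the number $\kappa=2/(1+C\epsilon)$ is at least $(3+\alpha)/2>1+\alpha$. Integrate $(r^{-\kappa}Z)'\ge-Cr^{\alpha-\kappa}$ from $r$ to $R$ and use Step 1. This gives $Z(r)\le Cr^{1+\alpha}$. As $\cE$ is nondecreasing, $\cE(r)\le Z(2r)/r\le Cr^\alpha$ for $r\le R/2$. Step 1 covers $r\ge R/2$, and \eqref{eq:J} gives the bound for $J$.
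\end{proof}

Since $\theta>\alpha$, we can sum over dyadic annuli. Then we apply Lemma \ref{lem:hardy} with $\sigma=\tau+\theta$. The result is a pair of bounds that do not depend on $R$:
\begin{equation}\label{eq:uniform}
\int_{\partial^*F\cap\bC_R}\ly^{-\tau-\theta}\big(|\nu-e|+\ly^{-\tau}\big)\le C,\qquad\int_{F\triangle H_t}\ly^{-1-\tau-\theta}\le C .
\end{equation}

\begin{lemma}\label{lem:translate}
For $|s|\ge1$ we have $a(t+s)-a(t)\ge-C|s|^\theta$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:perimeter} to $F$ with the height $t$, and to $F+se$ with the height $t+s$. The two sets have the same Euclidean excess. So the difference of their perimeters is
\[
a(t+s)-a(t)+\int_{\bC_R}(\chi_F-\chi_{H_t})\big[\partial_zk(x+se)-\partial_zk(x)\big]+\int_{\partial^*F\cap\bC_R}\big[\Psi(x+se,\nu)-\Psi(x,\nu)\big].
\]
We use \eqref{eq:small}, \eqref{eq:expand} and $\min\{1,|s|/\ly\}\le|s|^\theta\ly^{-\theta}$. They bound the two brackets by
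\[
C|s|^\theta\ly^{-1-\tau-\theta}\qquad\text{and}\qquad C|s|^\theta\ly^{-\tau-\theta}\big(|\nu-e|+\ly^{-\tau}\big)
\]
respectively. The lemma now follows from \eqref{eq:uniform} and \eqref{eq:almost}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:drift}]
With $i,j$ running from $1$ to $d$, we have
\[
\cS=-2\partial_z^2k+\partial_i\big(\partial_jh_{ij}+2\partial_zh_{in}-\partial_i\tr h\big).
\]
Integration over $D_R$ gives $a''(z)=-\frac12\int_{D_R}\cS(y,z)\,dy+O(\eta(R))$. Hence, for $s>0$,
\[
a(t+s)+a(t-s)-2a(t)=-\frac12\int_{\bC_R}(s-|z-t|)_+\,\cS+O(\eta(R)s^2).
\]

Take $s=8r\le2R$ and suppose that $|t|\le4r$. The function $(s-|z-t|)_+$ differs from $s-|t|$ by at most $\min\{|z|,s\}$. By \eqref{eq:mass} and dominated convergence, the last integral is $4\fm(s-|t|)+o(s)$ as $s\to\infty$, uniformly in $t$ and $R$. Lemma \ref{lem:translate} now gives
\[
-Cs^\theta\le-\fm s+o(s)+C\eta(R)s^2 .
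\]
Since $\fm>0$ and $\theta<1$, this is impossible when $r\ge r_0$ and $r\eta(R)\le c$, for suitable $r_0$ and $c$ depending on $(M,g)$. Thus $|t|>4r$.

Suppose that $t>4r$. The other case follows by taking complements. Then $B_{4r}\subset H_t$, and \eqref{eq:uniform} gives
\[
|B_{4r}\setminus F|\le Cr^{1+\tau+\theta}\le Cr^{n-1}.
\]
If $r_0$ is large, Lemma \ref{lem:density} shows that $\Omega$ contains a neighborhood of $\{|x|=2r\}$. The competitor $\Omega\cup M_{2r}$ has perimeter $P(\Omega;C_R)-P(\Omega;M_{2r})$. Hence $\partial\Omega$ does not meet $M_{2r}$.

The last two assertions of the theorem hold because $\eta(R)\to0$ in the first case, and $\eta(R)=O(R^{n-3-\tau})$ in the second, where $\tau$ is the original order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:schoen}(1)]
The minimizers $\Sigma\cap C_{R_i}$ meet a fixed compact set for all large $i$. Theorem \ref{thm:drift} gives $m\le0$, and Theorem \ref{thm:pmt} applies.
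\end{proof}

The conclusion $m\le0$ needs no assumption on the other ends. So the rigidity statement extends to arbitrary ends wherever the positive mass theorem with rigidity is available.

\subsection{A counterexample at the threshold}

We take a fixed metric of positive mass and choose a chart whose cylinders are slightly narrower at $z=0$.

\begin{proof}[Proof of Theorem \ref{thm:schoen}(2)]
Let $0<\mu\ll\kappa\ll1$ and $q=1+|x|^2$. Put
\[
g_0=\varphi^{\frac4{n-2}}\delta,\qquad\varphi=1+\mu q^{\frac{2-n}2}.
\]
Since $\Delta\varphi=-n(n-2)\mu q^{-(n+2)/2}$, the metric $g_0$ has positive integrable scalar curvature and mass $2\mu$. Define
\[
\Xi(y,z)=\big((1-\kappa f(q))y,\ z\big),\qquad f(q)=q^{\frac{3-n}2}-\tfrac14q^{\frac{2-n}2}.
\]
The map $\Xi$ is a diffeomorphism of $\R^n$, and $\partial^j(\Xi-\mathrm{id})=O(\kappa\lx^{4-n-j})$ for all $j$. So $g=\Xi^*g_0$ is AF of order $n-3$. This exceeds $\frac{n-2}2$ because $n\ge5$, so $g$ also has mass $2\mu$.

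The area element of the horizontal slices is $A\,dy$, where
\[
A=(\varphi\circ\Xi)^{\frac{2d}{n-2}}\,(1-\kappa f)^{d-1}\,(1-\kappa f-2\kappa|y|^2f').
\]
Regard $A$ as a function of $y$ and $\zeta=z^2$. Then
\[
\partial_\zeta\log A=-\kappa\big(d\,f'+2|y|^2f''\big)+O(\kappa^2q^{2-n})+O(\mu q^{-n/2}).
\]
Substituting $|y|^2=q-(1+\zeta)$, we find
\begin{align*}
-\big(d\,f'+2|y|^2f''\big)&=\frac{n-2}8q^{-\frac n2}+(1+\zeta)\,q^{-\frac{n+1}2}\Big(\frac{(n-1)(n-3)}2-\frac{n(n-2)}{8\sqrt q}\Big)\\
&\ge\frac38q^{-\frac n2}.
\end{align*}
As $q^{2-n}\le q^{-n/2}$, it follows that $\partial_\zeta\log A\ge\frac\kappa4q^{-n/2}$. Since $q$ increases with $\zeta$,
\[
\log A(y,z)-\log A(y,0)\ge\tfrac\kappa4z^2q^{-n/2}.
\]
On the other hand,
\[
|\partial_z\Xi|^2=1+4\kappa^2z^2|y|^2f'^2\le1+C\kappa^2z^2q^{-n/2}.
\]
For small $\kappa$ we conclude that $A(y,z)/|\partial_z\Xi|\ge A(y,0)$, with equality only when $z=0$.

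For $\nu_z\ge0$, the inequality $\nu_z\le(g^{ij}\nu_i\nu_j)^{1/2}|\partial_z|_g$ gives
\[
\Phi(x,\nu)\ge\frac{\sqrt{\det g}}{|\partial_z|_g}\,\nu_z=\frac{A(y,z)}{|\partial_z\Xi|}\,\nu_z .
\]
Since also $\Phi>0$, we get $\Phi(x,\nu)\ge A(y,0)\nu_z$ for all $\nu$, with strict inequality when $z\ne0$. By \eqref{eq:vertical}, every admissible $F$ satisfies
\[
P(F;\bC_R)\ge\int_{D_R}A(y,0)\,dy=P(H_0;\bC_R),
\]
and equality forces $F=H_0$.
\end{proof}

\subsection{Limits of isoperimetric regions}

Now let $n\ge3$. Note that $\tau<\frac{n-1}2\le n-2$. We use the following theorem.

\begin{theorem}[{\cite[Theorem 1.1]{FJ14}}]\label{thm:FJ}
Let $F\subset\R^n$ have finite perimeter and $|F|=|B_r|$, and put $\cD=\bar P(F)-\bar P(B_r)$. There is $p\in\R^n$ such that
\[
r^{-n-1}|F\triangle B_r(p)|^2+\int_{\partial^*F}\Big|\nu-\frac{x-p}{|x-p|}\Big|^2\le C(n)\,\cD .
\]
\end{theorem}

\begin{proposition}\label{prop:iso}
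Let $F$, $r$, $\cD$ and $p$ be as in Theorem \ref{thm:FJ}, and define $s$ by $V(F)=|B_s|$. Then $s=r(1+O(r^{-\tau}))$ and
\[
\Big|P(F)-\omega s^{n-1}-\cD+\fm s\Big(1-\frac{|p|^2}{r^2}\Big)_+\Big|\le\frac12\cD+o(s)
\]
as $s\to\infty$, uniformly in $F$.
\end{proposition}

\begin{proof}
Put $B=B_r(p)$, $G=F\triangle B$, $\varrho=|x-p|$, $N=\nabla\varrho$ and $Q=\cD+r^\alpha$. The vector fields below are bounded, smooth away from $p$, and have divergence integrable on $F\cup B$. So the divergence theorem applies to them. By rearrangement,
\begin{equation}\label{eq:rearrange}
\int_F\big(\lx^{-\sigma}+\varrho^{-\sigma}\big)\le C_\sigma r^{n-\sigma},\qquad0<\sigma<n .
\end{equation}

\emph{Step 1: a boundary estimate.} We have $1=N\cdot\nu+\frac12|\nu-N|^2$. Theorem \ref{thm:FJ}, Young's inequality and \eqref{eq:rearrange} with $\sigma=1+2\tau$ give
\[
\int_{\partial^*F}\lx^{-2\tau}\le\int_F\divv\big(\lx^{-2\tau}N\big)+C\cD\le CQ .
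\]
Consequently
\[
J:=\int_{\partial^*F}\lx^{-\tau}\big(|\nu-N|+\lx^{-\tau}\big)\le CQ .
\]

\emph{Step 2: a volume estimate.} Put
\[
K=\int_G\lx^{-1-\tau},\qquad K'=\int_G\lx^{-\tau}\Big(\frac1\varrho+\frac1r\Big).
\]
We claim that $K+K'\le CQ$. Since $\divv N=(n-1)/\varrho$ and $|F|=|B|$,
\[
\frac12\int_{\partial^*F}|\nu-N|^2=\cD+(n-1)\int_G\Big|\frac1\varrho-\frac1r\Big| .
\]
So the last integral is at most $C\cD$. Theorem \ref{thm:FJ} also gives $r^{-1-\tau}|G|\le Cr^{\alpha/2}\cD^{1/2}\le CQ$. For any $\delta>0$, Young's inequality now yields
\begin{equation}\label{eq:Kprime}
K'\le C\cD+\frac2r\int_G\lx^{-\tau}\le\delta K+C_\delta Q .
\end{equation}
Next consider $Y=\lx^{-1-\tau}\big(x-(x\cdot N)N\big)$. This field is tangent to the spheres about $p$, and $|Y|\le\lx^{-\tau}$. From $\divv\big(x-(x\cdot N)N\big)=(n-1)(1-x\cdot N/\varrho)$ we get
\[
\divv Y\ge(n-2-\tau)\lx^{-1-\tau}-(n-1)\lx^{-\tau}/\varrho .
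\]
We integrate this over $G$. There is no flux through $\partial B$, and $|Y\cdot\nu|\le\lx^{-\tau}|\nu-N|$ on $\partial^*F$. Hence $(n-2-\tau)K\le J+(n-1)K'$. Together with \eqref{eq:Kprime} for small $\delta$, this proves the claim.

\emph{Step 3: the expansion.} By \eqref{eq:expand} and \eqref{eq:rearrange},
\[
P(F)=\omega r^{n-1}+\cD+\int_F\divv(k_NN)+O(\epsilon J),\qquad V(F)=|F|+\frac12\int_F\tr h+O(r^{n-2\tau}).
\]
In particular $V(F)-|F|=O(r^{n-\tau})$, which gives $s=r(1+O(r^{-\tau}))$. Taylor's formula then gives
\[
\omega s^{n-1}=\omega r^{n-1}+\frac{n-1}r\big(V(F)-|F|\big)+O(r^\alpha).
\]
Put $\psi=\divv(k_NN)-\frac{n-1}{2r}\tr h$. By \eqref{eq:small}, $\int_G|\psi|\le C\epsilon(K+K')$. Steps 1 and 2 therefore show that
\[
P(F)=\omega s^{n-1}+\cD+\int_B\psi+O(\epsilon\cD+r^\alpha).
\]
Two integrations by parts give
\[
\int_B(r^2-\varrho^2)\,\cS=2(n-1)\int_B\tr h-2r\int_{\partial B}\big(\tr h-h(N,N)\big)=-4r\int_B\psi .
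\]
The function $\xi\mapsto(1-|\xi|^2)_+$ is bounded and Lipschitz. So, by \eqref{eq:mass} and dominated convergence,
\[
\int_B\psi=-\frac r4\int_{\R^n}\Big(1-\frac{|x-p|^2}{r^2}\Big)_+\cS=-\fm r\Big(1-\frac{|p|^2}{r^2}\Big)_++o(r)
\]
uniformly in $p$. Since $\alpha<1$ and $\epsilon$ is small, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
(1) As $M_1$ is precompact, $V(\hat\Omega)=V(\Omega)+O(1)$ and $P(\hat\Omega)\le P(\Omega)+O(1)$. Proposition \ref{prop:iso} gives the lower bound for $I(V)$. For the upper bound, apply it to a Euclidean ball, for which $\cD=0$ and $p$ is the center. We use $M_r$ if $m\ge0$, and $B_r(2re)$ if $m<0$, with $r$ chosen to give the volume $V$.

(2) Let $\Omega$ be isoperimetric and let $\delta>0$ be small. Apply Proposition \ref{prop:iso} to $\hat\Omega$ and compare with (1). This gives
\[
\tfrac12\cD+\fm s\min\{1,|p|^2/r^2\}\le o(s).
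\]
So $\cD=o(s)$ and $|p|=o(s)$. By Theorem \ref{thm:FJ},
\begin{equation}\label{eq:L1}
|\hat\Omega\triangle B_s|=o(s^n).
\end{equation}

The coordinate spheres of radius at least $1$ have positive mean curvature. Applying the divergence theorem to their unit normal field shows that $P(\Omega'\cap M_\lambda)\le P(\Omega')$ for $\lambda\ge1$ and every $\Omega'$ of finite volume. If $\Omega'\supset\Omega$ has finite volume larger than $V$, we can choose $\lambda$ so that $\Omega'\cap M_\lambda$ has volume $V$. Hence $P(\Omega)\le P(\Omega')$. Lemma \ref{lem:density} and \eqref{eq:L1} now show that, for large $s$, $\Omega$ contains $\{s/4\le|x|\le(1-\delta)s\}$. Taking $\Omega'=\Omega\cup M_{s/2}$ gives $P(\Omega;M_{s/2})=0$. Thus $M_{(1-\delta)s}\subset\Omega$.

For $\lambda\ge(1+\frac\delta2)s$ put $v(\lambda)=V(\Omega\setminus M_\lambda)$, which is $o(s^n)$ by \eqref{eq:L1}. The set $\Omega\cap M_\lambda$ contains $M_{s/2}$ and has perimeter at most $Cs^{n-1}$. Dilate its boundary in the chart by a factor $1+\mu$ with $0\le\mu\le1$. By \eqref{eq:small}, the volume grows by at least $c\mu s^n$ and the perimeter by at most $C\mu s^{n-1}$. Choosing $\mu$ so that the volume becomes $V$, we get
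\[
P(\Omega)\le P(\Omega\cap M_\lambda)+Cv/s .
\]
For almost every $\lambda$ we also have $P(\Omega\cap M_\lambda)+P(\Omega\setminus M_\lambda)\le P(\Omega)+C|v'|$. The Euclidean isoperimetric inequality therefore gives
\[
v^{1-1/n}\le C|v'|+Cv/s .
\]
The last term can be absorbed because $v=o(s^n)$. So $(v^{1/n})'\le-c$ as long as $v>0$, and $v$ vanishes at some $\lambda\le(1+\frac\delta2)s+o(s)$. Thus $\Omega\subset M_{(1+\delta)s}$.

(3) By Lemma \ref{lem:density}, applied to the complement, a set with noncompact area-minimizing boundary has infinite volume. So the volumes of the isoperimetric regions tend to infinity. If $m>0$, then by (2) their limit is $M$, which has no boundary. Hence $m\le0$, and Theorem \ref{thm:pmt} applies.
\end{proof}

\begin{remark}
In \cite{EK23} the manifold may have a compact boundary. The proofs of (1) and (2) are unchanged in that case, if $\partial M$ is not counted in the perimeter.
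\end{remark}

\appendix

\section{A weighted $L^p$ estimate for the Laplacian}

Let $d\ge3$, fix $p>d$, and let $\rho(y)=(1+t^2+|y|^2)^{1/2}$. For functions on $\R^d$ put
\[
\|f\|_{0,\beta}=\sup_y\rho(y)^{-\beta-d/p}\|f\|_{L^p(D_{\rho(y)/2}(y))},\qquad\|v\|_{2,\beta}=\sum_{j=0}^2\|D^jv\|_{0,\beta-j}.
\]
By the Sobolev inequality, $|v|+\rho|Dv|\le C\|v\|_{2,\beta}\,\rho^\beta$. Let $X_\beta$ be the space of functions with $\|v\|_{2,\beta}<\infty$, subject to the extra condition $v(0)=0$ when $\beta>0$. Let $Y_\beta$ be the space of functions with $\|f\|_{0,\beta}<\infty$. The following lemma is standard (compare \cite{Bar86}), but we need its uniformity in $t$.

\begin{lemma}\label{lem:weighted}
Let $2-d<\beta<1$ and $\beta\ne0$. Then $\Delta:X_\beta\to Y_{\beta-2}$ is an isomorphism, and the norm of its inverse is bounded independently of $t$. The same holds for every operator sufficiently close to $\Delta$ in operator norm.
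\end{lemma}

\begin{proof}
The substitution $y\mapsto(1+t^2)^{1/2}y$ reduces the lemma to the case $t=0$. Injectivity follows from Liouville's theorem. Let $\Gamma$ be the fundamental solution and let $\|f\|_{0,\beta-2}\le1$. Put
\[
v(y)=\int\Gamma(y-y')f(y')\,dy'\quad(\beta<0),\qquad v(y)=\int\big(\Gamma(y-y')-\Gamma(y')\big)f(y')\,dy'\quad(\beta>0).
\]
Split the integral into the regions $2^j\le\langle y'\rangle<2^{j+1}$ and apply H\"older's inequality. The regions with $2^j$ comparable to $\ly$ contribute at most $C\ly^\beta$.

If $\beta<0$, each smaller region contributes at most $C\ly^{2-d}2^{j(d-2+\beta)}$, and each larger one at most $C2^{j\beta}$. If $\beta>0$, the corresponding bounds are $C2^{j\beta}$ and $C\ly2^{j(\beta-1)}$. In both cases summation gives $|v|\le C\ly^\beta$. The interior $L^p$ estimates \cite[Theorem 9.11]{GT} then give $\|v\|_{2,\beta}\le C$. The last statement follows from the Neumann series.
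\end{proof}

\end{document}
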